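# The size of every gap of the almost Mathieu operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound every labelled gap of the almost Mathieu operator from above and below, for all irrational frequencies and all nonzero couplings. At critical coupling and bounded-type frequency the bounds are polynomial in the label, and the integrated density of states is Hölder continuous. In general, the gaps decay exponentially if and only if $|\log|\lambda||>2\beta(\alpha)$. We also show that the maximum of the Lyapunov exponent on a gap strictly decreases with the absolute value of the label.

## 1. Introduction

Let $\alpha\in(0,1)$ be irrational and let
$$(Hf)_j=f_{j+1}+f_{j-1}+2\lambda\cos 2\pi(\theta+j\alpha)\,f_j .$$
Write $\Sigma$, $N$ and $L$ for the spectrum, the integrated density of states and the Lyapunov exponent. For $k\ne0$, let $G_k$ be the interior of the closed interval $\{E:N(E)=\{k\alpha\}\}$, and let $h_k$ be the maximum of $L$ on that interval.

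We have $G_{-k}=-G_k$ and $h_{-k}=h_k$. By symmetry and Aubry duality, $G_k(-\lambda)=G_k(\lambda)=|\lambda|G_k(1/\lambda)$. So we assume throughout that
$$0<\lambda\le1,\qquad \gamma=-\log\lambda,\qquad k\ge1 .$$
Let $a_i$ be the partial quotients of $\alpha$ and $p_i/q_i$ its convergents, with $q_0=1$. Put $\beta=\limsup q_i^{-1}\log q_{i+1}$.

### Previous results

**Openness.** Following [CEY, P, AJ1, AJ2], Liu and Yuan [LY] proved that all $G_k$ are nonempty when $\beta<\infty$ and $\lambda<e^{-C\beta}$. Avila, You and Zhou [AYZ] proved this for all irrational $\alpha$ and all $\lambda<1$. Borgnia and Faust [BF] included $\lambda=1$ by showing that $h_k$ is nondecreasing in $\lambda$. Another proof for $\lambda=1$, by Avila, You and Zhou, is reported in [GJY]; I have not seen that manuscript. The qualitative Dry Ten Martini Problem is therefore solved.

**Size for $\lambda<1$.** For Diophantine $\alpha$, Leguil, You, Zhao and Zhou [LYZZ] proved exponential upper and lower bounds. Ge, You and Zhou [GYZ] then proved that $-k^{-1}\log|G_k|\to\gamma$. For $0<\beta<\infty$, Liu and Shi [LS] proved an exponential upper bound at small coupling, with a non-sharp exponent. Fedotov [F] described a finite series of gaps at small coupling.

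**Size for $\lambda=1$.** The quantitative results I know concern special frequencies or particular gaps [CEY, HS, AJ1, K, FP]. Positivity of $\dim_H\Sigma$ is known for a dense set of frequencies with large partial quotients [HLQZ], and for almost every frequency [QW]. Neither result covers the golden mean.

### New results

Given $k$, define $n$ by $q_n\le 2k<q_{n+1}$, and put
$$S_k=a_1+\dots+a_n+\frac{2k}{q_n},\qquad W_k=\min\Big\{1,\ \lambda^k\Big(\frac{q_{n+1}}{2k}\Big)^{2k/q_n}\Big\},\qquad \Delta(x)=\min_{1\le j\le x}\|j\alpha\| .$$
Here $\|\cdot\|$ is the distance to $\mathbb Z$. Note that $W_k\ge\lambda^k$.

**Theorem 1.** There is an absolute constant $C$ such that, for every irrational $\alpha$, every $\lambda\in(0,1]$ and every $k\ge1$:

(a) $h_k>h_{k+1}$;

(b) $\dfrac{\lambda^{Ck}}{Ck}\le h_k\le \dfrac{C\lambda^{q_n/C}}{q_n}$;

(c) $e^{-CS_k}\,\Delta(Ck)^3\,W_k\le |G_k|\le e^{CS_k}\,W_k$.

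**Corollary 2.** If $a_i\le a$ for all $i$, then, with $C$ absolute,
$$(2k)^{-Ca}\lambda^k\le|G_k|\le(2k)^{Ca}\lambda^k .$$
At $\lambda=1$ we have $(2k)^{-Ca}\le|G_k|\le Ca/k$, the function $N$ is Hölder continuous with exponent $1/(Ca)$, and $\dim_H\Sigma\ge1/(Ca)$.

**Corollary 3.** For every irrational $\alpha$, allowing $\beta=\infty$,
$$\liminf_{k\to\infty}\frac{-\log|G_k|}{k}=\max\{0,\gamma-2\beta\},\qquad \gamma\le\limsup_{k\to\infty}\frac{-\log|G_k|}{k}\le\gamma+C\beta .$$
Thus the gaps decay exponentially if and only if $\lambda<e^{-2\beta}$. For $\lambda<1$, the limit found in [GYZ] exists if and only if $\beta=0$.

The new content is the monotonicity in the label, the bounds at and uniformly near $\lambda=1$, and the sharp threshold for Liouville frequencies. For Diophantine $\alpha$ and fixed $\lambda<1$, I claim no improvement on the lower bound in [GYZ]. No earlier gap-opening theorem is used.

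### Method

We embed the almost Mathieu cocycles as a line in a symplectic surface of cocycles. The Hamiltonian flow of $L$ on this surface has constant period, which gives the exact area of $\{L\le\ell\}$. Potential theory turns that area formula into a sum rule for the $h_k$.

Several ideas come from elsewhere. The study of critical points of $L$ in gaps goes back to Riedel [R]. Two-parameter families of degree-one cocycles occur in the Buslaev–Fedotov monodromization method (see [F]). The Lax equation and its solution by factorization follow the classical $r$-matrix method [S]. Comb maps are due to Marchenko and Ostrovskii (see [EY]).

Below, $C$ and $c$ are positive absolute constants that may change from line to line.

## 2. Standard facts

**Continued fractions.** We have $|q_i\alpha-p_i|<1/q_{i+1}$, and
$$\|j\alpha\|\ge\|q_{i-1}\alpha\|>\frac1{2q_i}\qquad(0<|j|<q_i).$$
Put $x_j=\pi j\alpha$. If $J$ consists of at most $q_i$ consecutive integers, then distinct points of $\{x_j:j\in J\}+\pi\mathbb Z$ are more than $1/q_i$ apart. Also $q_{i+1}/q_i\le a_{i+1}+1$, so $\log q_n\le S_k$.

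The Denjoy–Koksma inequality says the following. The sum of a $\pi$-periodic function over $q_i$ consecutive $x_j$ differs from $q_i$ times its mean by at most its variation over a period.

**Cocycles.** Let $\omega=e^{2\pi i\alpha}$. A cocycle is an analytic map $A:\{|z|=1\}\to SL(2,\mathbb C)$, iterated over $z\mapsto\omega z$. Its Lyapunov exponent $L(A)\ge0$ is upper semicontinuous in $A$. Uniform hyperbolicity (UH) is an open condition.

For a UH cocycle, let $Q(z)$ act as $+1$ on the unstable line and as $-1$ on the stable line. Then $Q(\omega z)A(z)=A(z)Q(z)$. The function $Q$ is analytic in $z$, and $Q$ and $L$ depend real-analytically on analytic parameters. For families in $SU(1,1)$ or $SL(2,\mathbb R)$,
$$\delta L=\tfrac12\int\operatorname{tr}(QA^{-1}\delta A),\tag{1}$$
where the integral is the mean over the circle.

A continuous matrix function $B$ with $B(\omega z)A(z)=A(z)B(z)$ preserves both lines. By minimality of the rotation, it is a constant linear combination of $I$ and $Q$.

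We use two theorems of Avila [A]. First, $t\mapsto L(A(e^t\,\cdot))$ is convex and piecewise affine with integer slopes. Second, if $L(A)>0$ and this function is affine near $0$, then $A$ is UH.

**The almost Mathieu operator** (see [BJ, DF]). The functions $N$ and $L$ are continuous. The Thouless formula $L(E)=\int\log|E-E'|\,dN(E')$ holds, so $L$ is strictly concave on each gap. For $\lambda\le1$, $L$ vanishes exactly on $\Sigma$.

Off $\Sigma$ the transfer cocycle is UH. By gap labelling, the bounded gaps are the nonempty $G_j$. The degree of the unstable direction in $\mathbb{RP}^1$ is $j$ on $G_j$, up to one overall sign, and is $0$ on the two unbounded gaps.

## 3. A surface of cocycles

Put $\langle u\rangle=\sqrt{1+u^2}$, $D_\theta=\operatorname{diag}(e^{i\theta},e^{-i\theta})$, and
$$M(u,\phi,z)=\begin{pmatrix}\langle u\rangle e^{i\phi}&uz\\ uz^{-1}&\langle u\rangle e^{-i\phi}\end{pmatrix}.$$
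Then $M(u,\phi,e^{2i\theta})=D_{\phi/2+\theta}\,M(u,0,1)\,D_{\phi/2-\theta}$.

For real $\phi,s$, let $u=\sqrt\lambda\,e^s$ and $v=\sqrt\lambda\,e^{-s}$. Define the $SU(1,1)$ cocycles
$$A_{\phi,s}(z)=M(u,\phi,1)M(v,0,z),\qquad A'_{\phi,s}(z)=M(v,\phi-\pi\alpha,1)M(u,0,z^{-1}).$$
In both families, replacing $\phi$ by $\phi+\pi$ amounts to a constant conjugation combined with the involution $\iota:A(z)\mapsto-A(-z)$. So $L$ is a function on the cylinder $X_0=(\mathbb R/\pi\mathbb Z)\times\mathbb R$.

With $K(\theta)=D_{(\phi-\pi\alpha)/2}M(v,0,1)D_{-\theta}$, direct multiplication gives
$$K(\theta+\pi\alpha)\,A(e^{2i\theta})=A'(e^{2i\theta+i\pi\alpha})\,K(\theta).\tag{2}$$
Hence $A$ and $A'$ have the same exponent.

If $L(A_{\phi,s})>0$, then $A_{\phi,s}$ is UH. Indeed, $f(t)=L(A(e^t\,\cdot))$ is even. The coefficients of $z^{\pm1}$ in $A$ have rank one and trace $\lambda$, so $f(t)=|t|-\gamma+o(1)$ at infinity. By convexity and integrality of the slopes, $f(t)=\max\{f(0),|t|-\gamma\}$. This is constant near $0$ when $f(0)>0$.

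At such a point, the *label* $\kappa\in\mathbb Z$ is the degree of the unstable direction $\zeta(z)$, which lies on the unit circle. By (2), the corresponding degree for $A'$ is $\kappa-1$.

### Gluing the ends of the cylinder

Put $(\varepsilon,\psi)=(v,\phi)$ if $s>0$, and $(\varepsilon,\psi)=(-u,\phi-\pi\alpha)$ if $s<0$. Choose the representative $\psi\in[0,\pi)$ and set
$$E=2\langle\lambda/\varepsilon\rangle\cos\psi,\qquad r=\sqrt{\lambda^2+\varepsilon^2(1-E^2/4)}=|\varepsilon|\langle\lambda/\varepsilon\rangle\sin\psi .$$
This identifies $\{s\ne0,\ \psi\ne0\}$ with the part $\varepsilon\neq0$ of
$$U=\{(E,\varepsilon):|\varepsilon|<\sqrt\lambda,\ \varepsilon^2(E^2/4-1)<\lambda^2\}.$$
Let $X=X_0\cup U$ be the resulting real-analytic surface. It consists of $X_0$ and the line $\Lambda=\{\varepsilon=0\}$. On both sides of $\Lambda$,
$$d\phi\wedge ds=\frac{dE\wedge d\varepsilon}{2r},$$
so this area form extends analytically to $X$.

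Take $A$ for $\varepsilon>0$ and $A'$ for $\varepsilon<0$. Apply the Cayley conjugation
$$\begin{pmatrix}a+ib&c+id\\c-id&a-ib\end{pmatrix}\mapsto\begin{pmatrix}a+d&c+b\\c-b&a-d\end{pmatrix},$$
and then conjugate by $\operatorname{diag}(|\varepsilon|^{1/2},|\varepsilon|^{-1/2})$. With $z=e^{ix}$, the result in both cases is
$$A^0=\begin{pmatrix}E/2&\lambda+r\\ \frac{E^2/4-1}{\lambda+r}&E/2\end{pmatrix}\begin{pmatrix}\langle\varepsilon\rangle+\varepsilon\sin x&\varepsilon^2\cos x\\ \cos x&\langle\varepsilon\rangle-\varepsilon\sin x\end{pmatrix}.\tag{3}$$
This family is analytic on all of $U$.

Let $T_t=\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)$. At $\varepsilon=0$, a diagonal conjugation turns (3) into $T_{E/2}\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)T_{E/2+2\lambda\cos x}$. This is conjugate by a constant matrix to
$$\begin{pmatrix}E+2\lambda\cos x&-1\\1&0\end{pmatrix}.$$
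So, up to a shift of phase, **$\Lambda$ is the almost Mathieu family**.

We call $A$, $A'$ and $A^0$ the three *models*. On $X_+=\{L>0\}$ they are UH, so $L$ is analytic there. By upper semicontinuity, $L$ is continuous on $X$.

**Lemma 4.** The function $L:X\to[0,\infty)$ is proper. Only one component of $X_+$ carries unbounded values of $L$. As $\ell\to\infty$,
$$\operatorname{Area}\{L\le\ell\}=\pi(2\ell+\gamma)+o(1).$$

*Proof.* In $U$ we have $\varepsilon=O(1/|E|)$ as $|E|\to\infty$. Conjugate (3) diagonally so that the upper right entry of the first factor becomes $E/2$. The second factor becomes $I+O(1/|E|)$. The cocycle divided by $E$ therefore tends uniformly to the projection $\frac12\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$.

An invariant cone then gives $L=\log|E|+o(1)$ uniformly. By continuity this also holds where $\psi=0$. For large $R$, the set $\{|E|>R\}$ is connected and has compact complement in $X$. This proves the first two assertions.

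For fixed $\psi$, the condition $|E|\le R$ reads
$$|s|\le\log R-\log|2\cos\psi|+\gamma/2+o(1),$$
uniformly in $\psi$. Integrate and use $\int_0^\pi\log|2\cos\psi|\,d\psi=0$. ∎

**Lemma 5.** In each model, only scalar matrices commute with all values of the cocycle. On $X_+$, the function $Q$ has both positive and negative Fourier modes.

*Proof.* The mean of the second factor is a nonzero scalar. So a commuting matrix commutes with the first factor and with each Fourier coefficient of the second. Off $\Lambda$, these coefficients generate the full matrix algebra. On $\Lambda$ they include $\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$, up to a factor, and this matrix does not commute with the first factor of (3). In both cases only scalars remain.

A constant $Q$ would commute with the cocycle, so $Q$ is not constant. It is conjugate by a constant matrix to a real function, so it has modes of both signs. ∎

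## 4. The area formula and monotonicity

Let $V=L_\phi\,\partial_s-L_s\,\partial_\phi$ be the Hamiltonian vector field of $L$. It is analytic on $X_+$. For a matrix function $F$, write $F_0$ for its mean and $F_{>0}$ for the sum of its positive Fourier modes.

**Lemma 6 (Lax equation).** In each model, at every point of $X_+$ where the model is defined,
$$(VA)(z)=B(\omega z)A(z)-A(z)B(z),\qquad B=iQ_{>0}+b.\tag{4}$$
Here $b\in sl(2,\mathbb C)$ is independent of $z$ and depends continuously on the point.

*Proof.* **Step 1: an identity for one factor.** For traceless $P$, put
$$P^\flat=\begin{pmatrix}P_{11}/2&0\\P_{21}&P_{22}/2\end{pmatrix}.$$
Let $M=M(u,\phi,1)$, and let $P,P'$ be traceless with $P'M=MP$. Put
$$l_\phi=\tfrac12\operatorname{tr}(PM^{-1}\partial_\phi M),\qquad l_u=\tfrac12\operatorname{tr}(PM^{-1}u\partial_uM).$$
We claim that
$$i(P'^\flat M-MP^\flat)=l_\phi\,u\partial_uM-l_u\,\partial_\phi M.\tag{5}$$

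Write $MP=(w_{ij})$ and $g=\langle u\rangle e^{i\phi}$, and put $\xi_\pm=\frac12(\bar gw_{11}\pm gw_{22})$. Tracelessness says $2\xi_+=u(w_{12}+w_{21})$. We have
$$P_{11}=\bar gw_{11}-uw_{21},\qquad P_{21}=gw_{21}-uw_{11},$$
$$P'_{11}=\bar gw_{11}-uw_{12},\qquad P'_{21}=\bar gw_{21}-uw_{22}.$$
Substitution gives $l_\phi=i\xi_-$ and $l_u=\xi_+/(1+u^2)$. Both sides of (5) then equal
$$i\begin{pmatrix}g\,\dfrac{u^2\xi_--\xi_+}{1+u^2}&u\xi_-\\ u\xi_-&\bar g\,\dfrac{u^2\xi_-+\xi_+}{1+u^2}\end{pmatrix}.$$

**Step 2: the model $A$.** Temporarily treat $u,v,\phi_1,\phi_2$ as independent, with $M_1=M(u,\phi_1,1)$ and $M_2=M(v,\phi_2,z)$. Put $\tilde Q=M_2QM_2^{-1}$, and write $F^+=F_{>0}+F_0^\flat$.

The relation $Q(\omega z)M_1=M_1\tilde Q(z)$ holds mode by mode. Applying (5) to the means and using (1), we get
$$i\big(Q^+(\omega z)M_1-M_1\tilde Q^+\big)=(L_{\phi_1}u\partial_u-uL_u\partial_{\phi_1})M_1.$$

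For the second factor, put $\hat F=D_{-\theta}FD_\theta$, where $z=e^{2i\theta}$. Then $\hat M_2$ is constant. Inspection of the entries gives
$$\widehat{F^+}=\hat F_{>0}+\hat F_0-(\hat F_0)^\flat .$$
So the same argument applies with the opposite sign:
$$i\big(\tilde Q^+M_2-M_2Q^+\big)=-(L_{\phi_2}v\partial_v-vL_v\partial_{\phi_2})M_2.$$

Now
$$M_1M_2=D_{-\phi_2/2}\,M(u,\phi_1+\phi_2,1)M(v,0,z)\,D_{\phi_2/2}.$$
Thus $L_{\phi_1}=L_{\phi_2}=L_\phi$. At $\phi_2=0$, the derivatives of $M_1M_2$ in $\phi_1$ and in $\phi_2$ differ by a commutator with a constant matrix. Since $\partial_s=u\partial_u-v\partial_v$, the product rule gives (4).

**Step 3: the other models.** The cocycle $A'_{\phi,s}(z^{-1})$ is the first model at frequency $-\alpha$ and parameters $(\phi-\pi\alpha,-s)$. Hence $VA'$ has the form in (4) with $B=-iQ_{<0}+\text{const}$. Adding $iQ$ to $B$ does not change the equation and gives the required form.

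A parameter-dependent conjugation that is constant in $z$ preserves the form (4). So (4) holds for $A^0$ when $\varepsilon\ne0$. By Lemma 5, the map $b\mapsto[b,A^0(\cdot)]$ is injective on $sl(2,\mathbb C)$ throughout $U$. Hence $b$ and (4) extend continuously to $\varepsilon=0$. ∎

**Proposition 7.** For every $\ell>0$, the level set $\Gamma_\ell=\{L=\ell\}$ is a circle, and
$$\operatorname{Area}\{L\le\ell\}=\pi(2\ell+\gamma).\tag{6}$$

*Proof.* Suppose $V$ vanishes at a point of $X_+$. By (4), $iQ_{>0}+b=c_1I+c_2Q$ for constants $c_1,c_2$. If $c_2\ne0$, then $Q$ has no negative modes. If $c_2=0$, it has no positive modes. Both contradict Lemma 5.

So $L:X_+\to(0,\infty)$ is a proper submersion, and hence a trivial fibration. By Lemma 4 the fibre is connected, so it is a circle. The period $T(\ell)$ of $V$ on $\Gamma_\ell$ is real-analytic in $\ell$. By the coarea formula, it equals the derivative of $\operatorname{Area}\{L\le\ell\}$.

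Take $\ell$ so large that $\Gamma_\ell$ avoids $\{s=0\}$. Cover the orbit by the models $A$ for $s>0$, $A'$ for $s<0$, and $A^0$. The transitions are constant conjugations, possibly combined with $\iota$, and they preserve the form (4).

Patching along two full turns gives a continuous, piecewise smooth path of cocycles $A_t$, $0\le t\le2T$, satisfying (4). The involution $\iota$ occurs an even number of times, so $A_{2T}=KA_0K^{-1}$ for a constant matrix $K$.

Solve
$$\dot g^+=B_tg^+,\qquad \dot g^-=(B_t-iQ_t)g^-,\qquad g_0^\pm=I,$$
where subscripts now denote time. Then $g^+_t$ has no negative modes and $g_t^-$ has no positive modes. Both conjugate the initial cocycle to $A_t$:
$$A_t(z)=g_t^\pm(\omega z)A_0(z)g_t^\pm(z)^{-1}.$$
In particular $Q_t=g_t^+Q_0(g_t^+)^{-1}$, which gives $g_t^-=g_t^+e^{-itQ_0}$.

Each $K^{-1}g^\pm_{2T}$ conjugates $A_0$ to itself, so it is a linear combination of $I$ and $Q_0$. Its Fourier series is one-sided, so it is scalar by Lemma 5. Thus $e^{-2iTQ_0}$ is scalar, that is, $\sin 2T=0$.

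It follows that $T$ is constant for large $\ell$. By analyticity it is constant for all $\ell>0$. So the area is affine in $\ell$, and Lemma 4 identifies it. ∎

Let $J_k=\{1-k,\dots,k\}$.

**Proposition 8.**

(i) If $\ell>h_k$, every point of $\Gamma_\ell\cap X_0$ has its label in $J_k$.

(ii) If $0<\ell\le h_k$, then for every $s\in\mathbb R$ and $j\in J_k$, some point $(\phi,s)\in\Gamma_\ell$ has label $j$.

(iii) We have $h_k\ge h_{k+1}$, strictly if $h_{k+1}>0$.

*Proof.* On $X_+\cap X_0$, put $\chi=\kappa-(1+e^s)^{-1}$. The degree of the unstable direction of $A^0$ is locally constant on $U\cap X_+$. It equals $\kappa$ for $\varepsilon>0$ and $\kappa-1$ for $\varepsilon<0$. Therefore $\chi$ extends continuously to $X_+$, and on $\Lambda$ it equals that degree. On the points of $X_0$ with label $j$, it lies in $(j-1,j)$ and determines $s$.

Since $\Gamma_\ell$ is connected, $\chi(\Gamma_\ell)$ is an interval. This interval contains $0$. It contains an integer $j\ne0$ exactly when $\ell\le h_{|j|}$. So it lies in $(-k,k)$ if $\ell>h_k$, and it contains $[-k,k]$ if $\ell\le h_k$. This proves (i), (ii) and $h_k\ge h_{k+1}$.

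Suppose $h_k=h_{k+1}=\ell>0$. By strict concavity of $L$ on a gap, $\chi=k$ at exactly one point of the circle $\Gamma_\ell$. But $\chi$ also takes the values $0$ and $k+1$ on that circle, which is impossible. ∎

## 5. A sum rule

Let $\mathbb H$ be the upper half-plane, and fix $s$. For $\operatorname{Im}\phi\ge0$, the Möbius action of $A_{\phi,s}(z)$ maps the closed unit disc into itself. We have $A\binom\zeta1=\tau\binom{\zeta'}1$ with
$$\tau=e^{-i\phi}\langle u\rangle\langle v\rangle\Big(1+\frac{v}{\langle v\rangle}z^{-1}\zeta\Big)\Big(1+\frac u{\langle u\rangle}e^{i\phi}\zeta_1\Big),\qquad \zeta_1=M(v,0,z)\cdot\zeta .$$
Define $\log\tau$ using $-i\phi$ and the principal logarithms of the other factors. Let $\Theta_s(\phi)$ be the limiting Birkhoff average of $i\log\tau$, started at $\zeta=0$ and averaged over $z$. This is the usual complex rotation number. It has the following properties.

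- We have $\operatorname{Im}\Theta_s=L$. The function $\Theta_s(\phi)-\phi$ is bounded and $\pi$-periodic.
- On $\mathbb H$ the disc is strictly contracted. The attracting invariant section is holomorphic in $\phi$, so $\Theta_s:\mathbb H\to\mathbb H$ is holomorphic.
- The map $\Theta_s$ is continuous on $\overline{\mathbb H}$. For the imaginary part, use upper semicontinuity where $L=0$ and UH elsewhere. For the real part, the argument of an iterated multiplier varies by less than $\pi$ over the disc. So the averaged sums are additive up to $\pi$, and the averages converge uniformly in $\phi$.
- On $\mathbb R$, the real part is the fibered rotation number. It is nondecreasing, because the lifted circle maps increase with $\phi$.
- At a point with label $j$, we have $\operatorname{Re}\Theta_s\equiv x_j \pmod\pi$. Indeed, along the unstable section, $-\arg\tau$ is half the increment of $\arg\zeta$.

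For $t>0$, the bounded harmonic function $\operatorname{Re}(\Theta_s(\phi+t)-\Theta_s(\phi))$ has nonnegative boundary values. Hence $\operatorname{Re}\Theta_s'\ge0$. Since $\Theta_s'\to1$ at $i\infty$, the inequality is strict. So $\Theta_s$ is injective on $\mathbb H$, and the boundary of its image is $\Theta_s(\mathbb R)$.

Define $y_s=\operatorname{Im}\Theta_s^{-1}$ on $\Theta_s(\mathbb H)$, and $y_s=0$ on the rest of $\overline{\mathbb H}$. This function is continuous, nonnegative, subharmonic and $\pi$-periodic.

The periodic Poisson kernel and Green function are
$$P_t(\rho)=\sum_{l\in\mathbb Z}\frac t{t^2+(\rho+l\pi)^2}=\sum_{r\in\mathbb Z}e^{-2|r|t+2ir\rho},$$
$$\mathcal G(w,w')=\log\Big|\frac{\sin(w-\overline{w'})}{\sin(w-w')}\Big|=\int_{|\ell-\eta|}^{\ell+\eta}P_t(\rho-\rho')\,dt,$$
where $w=\rho+i\eta$ and $w'=\rho'+i\ell$. We claim that
$$y_s(w)=\eta-\frac1{2\pi}\int_0^\pi\mathcal G(w,\Theta_s(\phi))\,d\phi.\tag{7}$$

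Suppose $w=\Theta_s(\phi_0)$ with $\phi_0\in\mathbb H$. Then $\mathcal G(w,\Theta_s(\phi))-\mathcal G(\phi_0,\phi)$ is bounded, periodic and harmonic in $\phi$. Its boundary mean equals its limit $2\eta-2\operatorname{Im}\phi_0$ at infinity, which gives (7). For $w$ outside the closure of the image, omit the subtracted term.

The remaining $w$ lie on countably many vertical lines. Both sides of (7) are subharmonic and agree almost everywhere, so they agree everywhere.

Now set
$$Y(w)=\int_{\mathbb R}y_s(w)\,ds\ge0,\qquad Z_k=\{x_j:j\in J_k\}+\pi\mathbb Z .$$
By (6), the image of area measure on $X_+\cap X_0$ under $(\phi,s)\mapsto\Theta_s(\phi)$ has the form $2\pi\,d\nu_\ell(\rho')\,d\ell$. Here the $\nu_\ell$ are probability measures on $\mathbb R/\pi\mathbb Z$. Proposition 8 gives
$$\nu_\ell\text{ is carried by }Z_k\ \text{ for }\ell>h_k,\qquad Y=0\text{ on }Z_k+i\eta\ \text{ for }0<\eta\le h_k.\tag{8}$$

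The horizontal mean of $\mathcal G$ is $2\min(\eta,\ell)$. Also, by (6),
$$\frac1\pi\iint(\eta-L)_+\,d\phi\,ds=\eta(\eta+\gamma).$$
Separating the mean in (7) and integrating in $s$ gives the **sum rule**
$$Y(\rho+i\eta)=\eta(\eta+\gamma)-\int_0^\infty\!\!\int\!\int_{|\ell-\eta|}^{\ell+\eta}\big(P_t(\rho-\rho')-1\big)\,dt\,d\nu_\ell(\rho')\,d\ell.\tag{9}$$
The integral converges absolutely. In particular, $Y(\cdot+i\eta)$ has mean $\eta(\eta+\gamma)$.

We also need a local version. By (7), $\Delta y_s$ is the image of $d\phi$ under $\Theta_s$, restricted to $\mathbb H$. Apply the Poisson–Jensen formula to $y_s$ on the strip $0<\operatorname{Im}w<R$, and integrate in $s$. With $\nu_\ell$ extended periodically to $\mathbb R$, this gives
$$Y(w)+\int_0^R\!\!\int_{\mathbb R}\mathcal G_R\,d\nu_\ell(\rho')\,d\ell=\int_{\mathbb R}\mathcal K_R\,Y(\rho'+iR)\,d\rho'.\tag{10}$$
Here, with $\sigma=\cosh(\pi(\rho-\rho')/R)$,
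$$\mathcal K_R=\frac1{2R}\,\frac{\sin(\pi\eta/R)}{\sigma+\cos(\pi\eta/R)},\qquad \mathcal G_R=\frac12\log\frac{\sigma-\cos(\pi(\eta+\ell)/R)}{\sigma-\cos(\pi(\eta-\ell)/R)} .$$
Both kernels decrease in $|\rho-\rho'|$. For $\eta\le R/2$, they satisfy
$$\mathcal K_R\le\frac{C\eta}{R^2}e^{-\pi|\rho-\rho'|/R},\qquad \int_0^R\sup_{\rho'}\mathcal G_R\,d\ell\le\int_0^R\log\frac{\ell+\eta}{|\ell-\eta|}\,d\ell\le C\eta\log\frac R\eta,\tag{11}$$
$$\mathcal G_R\ge c\eta/\ell\qquad\text{if }\ \eta\le\ell\le R/2\ \text{ and }\ |\rho-\rho'|\le\ell.\tag{12}$$

## 6. The heights

Fix $k$, and write
$$h=h_k,\quad S=S_k,\quad Z=Z_k,\quad q=q_n,\quad q'=q_{n+1},\quad d=\Delta(2k),\quad \ell_0=\frac{2\pi k}{qq'} .$$
Then $1/(2q')<d<1/q'$. We use three properties of $Z$:

- It is $1/q'$-separated.
- It is a union of $\lceil2k/q\rceil$ sets, each $1/q$-separated.
- Each of its points has at least $\lfloor2k/q\rfloor$ points of $Z$ within distance $\ell_0$, counting itself. These come from the indices in the same residue class modulo $q$.

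### Proof of Theorem 1(a) and (b)

*Upper bound.* We may assume $h>0$. Take $\eta=h$ and $R\ge2h$. By (10) and (11), the variation of $Y(\cdot+ih)$ over a period is at most
$$ChR^{-2}\cdot R(R+\gamma)+Ch\log(R/h).$$
By (8), this function vanishes at $q$ consecutive $x_j$. The Denjoy–Koksma inequality therefore gives
$$q(h+\gamma)\le C_1\big(\gamma/R+\log(R/h)\big).$$
Choose $R=2h+2C_1/q$. Then
$$qh+\frac{q\gamma}2\le C_1\log\Big(2+\frac{2C_1}{qh}\Big).$$
This implies first $qh\le C$, and then $qh\le Ce^{-q\gamma/C}$.

*Lower bound.* Let $\overline m(R)$ be the largest number of points of $Z$ in an interval of length $R$. Let
$$\underline m(\ell)=\min_{x\in Z}\#\big(Z\cap[x-\ell,x+\ell]\big)\ge1 .$$
Suppose $h<\eta\le R/2$. Sum (10) over $w=x_j+i\eta$, $j\in J_k$. Using $Y\ge0$, (8), (11) and (12), we obtain
$$\int_\eta^{R/2}\underline m(\ell)\,\frac{d\ell}\ell\le C\,\overline m(R)\Big(1+\frac\gamma R\Big).\tag{13}$$

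First take $R=1/q$, so that $\overline m(R)\le4k/q$. If $q\gamma\ge1$, then (13) gives $h\ge e^{-Ck\gamma}/(2q)$, which suffices.

If $q\gamma<1$, use $\underline m(\ell)\ge k/q$ for $\ell\ge\ell_0$. Then (13) gives $\max(h,\ell_0)\ge c/q$. So either $h\ge c/q$, which suffices, or $q'\le Ck$. In the latter case take $R=1/q'$, for which $\overline m(R)=1$. Then (13) gives
$$h\ge\frac c{q'}\,e^{-Cq'\gamma}\ge\frac{\lambda^{Ck}}{Ck}.$$

This proves (b). In particular every $h_k$ is positive, and (a) follows from Proposition 8(iii). ∎

### The sharp exponent

Put
$$F_t(\rho)=\sum_{j\in J_k}\big(P_t(\rho-x_j)-1\big)=\sum_{x\in Z}\frac t{t^2+(\rho-x)^2}-2k .$$

**Lemma 9.** $\displaystyle\int_{1/q}^\infty\|F_t\|_\infty\,dt\le CS$.

*Proof.* Let $F_t^*$ be the average of $F_t(\cdot-x_l)$ over $0\le l<\lceil1/t\rceil$. For $t\ge1$, we have $F_t^*=F_t$.

Suppose $1/q_{i+1}\le t<1/q_i$ with $i<n$. Then $F_t-F_t(\cdot-x_l)$ is a difference of two sums of $P_t(\cdot-x_j)$, each over $l<q_{i+1}$ consecutive indices. By separation, each sum is at most $C(1/t+q_{i+1})\le Cq_{i+1}$. Therefore
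$$\int_{1/q}^\infty\|F_t-F_t^*\|_\infty\,dt\le C\sum_{i<n}\frac{q_{i+1}}{q_i}\le CS .$$

With $\delta_r=\|r\alpha\|$, the Fourier series gives
$$\|F_t^*\|_\infty\le2\sum_{r\ge1}e^{-2rt}\min\{2k,\ \delta_r^{-1},\ t\delta_r^{-2}\}.$$

Consider $q_i\le r<q_{i+1}$ with $i<n$. The $r$-th term has integral at most $\min\{(r\delta_r)^{-1},(r\delta_r)^{-2}\}$. The points $r\alpha$, together with $0$, are $1/(2q_{i+1})$-separated modulo $1$.

Those $r$ with $\delta_r<1/(4q_i)$ differ from one another by at least $q_i$. By Cauchy–Schwarz, they contribute at most
$$\Big(\sum r^{-2}\Big)^{1/2}\Big(\sum\delta_r^{-2}\Big)^{1/2}\le Cq_{i+1}/q_i .$$
The other $r$ in this range contribute at most
$$q_i^{-2}\sum_{\delta_r\ge1/(4q_i)}\delta_r^{-2}\le Cq_{i+1}/q_i .$$

For $r\ge q$, the integral over $t\ge1/q$ is at most $e^{-2r/q}\min\{2k/q,(q\delta_r)^{-2}\}$. Over any $q$ consecutive values of $r$, these minima sum to at most $2k/q+C$. Adding all the contributions proves the lemma. ∎

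**Proposition 10.** $e^{-CS}d^2W_k\le h\le e^{CS}W_k$.

*Proof.* Sum (9) over the points $x_j+ih$, $j\in J_k$, where $Y$ vanishes. The conditions $|\ell-h|<t<\ell+h$ and $|t-h|<\ell<t+h$ are equivalent. Dividing by $2h$ therefore gives the exact identity
$$k(h+\gamma)=\int_0^\infty\min(1,t/h)\Big(\int F_t\,d\tilde\nu_t\Big)dt.\tag{14}$$
Here $\tilde\nu_t$ is the average of $\nu_\ell$ over $|t-h|<\ell<t+h$. It is a probability measure, carried by $Z$ when $t>2h$.

By Theorem 1(b), we can choose $t_0=C_2/q\ge\max(2h,1/q)$ with $C_2$ absolute. Then $kh$, $kt_0$ and $|\log t_0|$ are $O(S)$. By Lemma 9, the part of (14) with $t>t_0$ is also $O(S)$.

*Upper bound.* Write $Z$ as a union of $m=\lceil2k/q\rceil$ disjoint sets, each $1/q$-separated. From each set select the point nearest to $\rho$. The unselected points contribute at most $Cmq^2t$ to $F_t(\rho)$. The selected points are $1/q'$-separated. Hence
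$$F_t\le\frac1t+\sum_{l=1}^{m-1}\frac t{t^2+(l/2q')^2}+Cmq^2t .$$
Insert this in (14) and use $(m-1)!\ge(m/e)^{m-1}$:
$$k\gamma\le\log\frac1h+\sum_{l=1}^{m-1}\log\frac{Cq'}{lq}+CS\le\log\frac1h+\frac{2k}q\log\frac{q'}{2k}+CS .$$
Together with $h\le C$, this is the upper bound.

*Lower bound.* If $h\ge\ell_0$, then $h\ge d$ and we are done. So let $h<\ell_0$, and put $m'=\lfloor2k/q\rfloor$. We have $F_t\ge-2k$ everywhere. On $Z$,
$$F_t\ge-2k+\frac1t+(m'-1)\frac t{t^2+\ell_0^2}.$$
Use the first bound for $t<2h$ and the second for $2h<t<t_0$. Since $t_0/\ell_0\ge q'/(2\pi k)$, (14) gives
$$k\gamma\ge\log\frac1h+(m'-1)\log\frac{q'}{2k}-CS .$$
The claim follows because $m'-1\ge2k/q-2$ and $2k/q'\ge d$. ∎

## 7. The lengths: proof of Theorem 1(c)

### Upper bound

We use the Combes–Thomas argument. Conjugating $H$ by the weight $e^{\eta j}$ changes it by at most $2\sinh\eta$ in norm. If $2\sinh\eta<\operatorname{dist}(E,\Sigma)$, the Green function therefore decays at rate $\eta$, so $L(E)\ge\eta$.

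At the midpoint of $G_k$ this gives
$$|G_k|\le4\sinh h\le Ch.\tag{15}$$
Now apply Proposition 10.

### Lower bound

The function $\Theta(E)=\pi+i\int\log(E-E')\,dN(E')$ satisfies $\operatorname{Re}\Theta'>0$ on $\mathbb H$ and has continuous boundary values $\pi N+iL$. It maps $\mathbb H$ conformally onto the comb
$$\mathcal D=\{0<\operatorname{Re}w<\pi,\ \operatorname{Im}w>0\}\setminus\bigcup_{j\ne0}\big(\pi\{j\alpha\}+i(0,h_{|j|}]\big).$$
Let $y=\operatorname{Im}\Theta^{-1}$, a positive harmonic function on $\mathcal D$. By symmetry, $\Theta(it)=\pi/2+iL(it)$, and $L(it)\le\log(t+4)$. Hence $y(\pi/2+i\ell)\ge1$ for $\ell\ge2$.

We carry this bound down to the tip of the $k$-th slit by Harnack's inequality. Along a path of length $l$ that stays at distance at least $\delta$ from $\partial\mathcal D$, the function $\log y$ changes by at most $Cl/\delta$.

**Step 1: down to height of order $1/q$.** By Theorem 1(b), fix $C_3\ge2$ such that $h_j\le(C_3-1)/q_m$ whenever $2j\ge q_m$. The set
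$$Z^{(m)}=\{x_j:2|j|<q_m\}+\pi\mathbb Z$$
is $1/q_m$-separated. For $0<\rho<\pi$ and $\ell\ge C_3/q_m$, the distance from $\rho+i\ell$ to $\partial\mathcal D$ is at least $\min\{1/q_m,\operatorname{dist}(\rho,Z^{(m)})\}$.

Call $\rho+iC_3/q_m$ *$m$-good* if $0<\rho<\pi$ and $\operatorname{dist}(\rho,Z^{(m)})\ge1/(4q_m)$. At $0$-good points, $y\ge c$.

From an $(m+1)$-good point, move up to height $C_3/q_m$. Then move horizontally away from the nearest point of $Z^{(m)}$ until the point is $m$-good. This path has length at most $C/q_m$ and stays at distance at least $1/(4q_{m+1})$ from $\partial\mathcal D$. So $\log y$ changes by at most $Ca_{m+1}$ along it.

By induction, $y\ge e^{-CS}$ at all $n$-good points.

**Step 2: down to the tip.** Let $x=\pi\{k\alpha\}$ and $w_k=x+ih$. By Theorem 1(a), the part of $\partial\mathcal D$ above height $h$ lies over
$$Z'=\{x_j:|j|<k\}+\pi\mathbb Z .$$
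This set contains $Z^{(n)}$, and its distance from $x$ is at least $\pi d$.

Put $b=3/(4q')$ if $q'<8k$, and $b=3/(4q)$ otherwise. There is an open interval $I$ of length $b$, with endpoint $x$, that misses $Z'$. In the first case this follows from $b<\pi d$.

In the second case, write $k-j=lq+l'$ with $l\ge0$ and $0\le l'<q$. Then $l|q\alpha-p_n|<1/(4q)$. If $l'\ne0$, it follows that $\|(k-j)\alpha\|>1/(4q)$. The nearby points with $l'=0$ all lie on one side of $x$, and we take $I$ on the other side.

The half-strip $I\times(h,\infty)$ lies in $\mathcal D$. Let $w'$ be the point at height $h+b$ on its axis. As in Step 1, $w'$ is joined to an $n$-good point by a path of length at most $C/q$, at distance at least $b/2$ from $\partial\mathcal D$. Since $1/(bq)\le CS$, we get $y(w')\ge e^{-CS}$.

Let $w''=w_k+(\pm1+i)d/4$, with the sign chosen so that $w''$ lies in the half-strip. Map the half-strip to a half-plane by a cosine. Harnack's inequality there gives
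$$y(w'')\ge c(d/b)^2y(w')\ge e^{-CS}d^2 .$$
The open upper half-disc of radius $\pi d$ centred at $w_k$ also lies in $\mathcal D$. Harnack's inequality in this half-disc gives
$$y(w_k+ir)\ge c\,\frac rd\,y(w'')\ge e^{-CS}rd\qquad(0<r\le d).\tag{16}$$

**Step 3: the tip is isolated.** Let $C_4\ge2$ be a large absolute constant, and let $m$ be minimal with $q_m\ge C_4k$. The two bounds in Theorem 1(b) give $h_j\le h/2$ whenever $2j\ge q_m$.

If $2|j|<q_m$ and $j\ne k$, then $0<|j-k|<q_m$. Hence
$$\|(j-k)\alpha\|\ge\|q_{m-1}\alpha\|\ge\Delta(C_4k).$$
Put $r=\min\{h/4,\Delta(C_4k)\}\le d$. The open disc of radius $2r$ about $w_k$ then meets $\partial\mathcal D$ only in the $k$-th slit. So this slit has harmonic measure at least $c$ when seen from $w_k+ir$.

By conformal invariance, this is the harmonic measure of $G_k$ in $\mathbb H$, seen from $\Theta^{-1}(w_k+ir)$. That measure is at most $|G_k|/(\pi y(w_k+ir))$. By (16) and Proposition 10,
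$$|G_k|\ge e^{-CS}\,d\,\min\{h,\Delta(C_4k)\}\ge e^{-CS}\Delta(C_4k)^3\,W_k .$$
This completes the proof of Theorem 1. ∎

## 8. Proofs of the corollaries

**Corollary 2.** If all $a_i\le a$, then
$$S_k\le Ca\log(2k),\qquad \Delta(Ck)\ge\frac c{ak},\qquad 1\le\Big(\frac{q_{n+1}}{2k}\Big)^{2k/q_n}\le e^{q_{n+1}/q_n}\le e^{a+1}.$$
Theorem 1(c) gives the two-sided bound. Theorem 1(b) and (15) give $|G_k|\le C/q_n\le Ca/k$.

Now let $\lambda=1$ and $N(E')-N(E)=\epsilon>0$. The open interval $(N(E),N(E'))$ contains some $\{k\alpha\}$ with $1\le k\le Ca/\epsilon$. Hence
$$E'-E\ge|G_k|\ge\Big(\frac{\epsilon}{Ca}\Big)^{Ca}.$$
This is the Hölder bound. The dimension bound follows from the mass distribution principle applied to $dN$. ∎

**Corollary 3.** We have $a_i\le q_i/q_{i-1}$ and $\sum_{i\le n}q_i\le4q_n$. So $S_k=o(k)$ for every irrational $\alpha$. Also,
$$\max\{0,\gamma-2\beta\}-o(1)\le\frac{-\log W_k}k\le\gamma,\qquad \limsup_{k\to\infty}\frac{-\log\Delta(Ck)}k\le C\beta .$$
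By Theorem 1(c), the lower limit is at least $\max\{0,\gamma-2\beta\}$ and the upper limit is at most $\gamma+C\beta$. This settles the case $\beta=0$.

Along $k=\lfloor(q_{n+1}-1)/2\rfloor$, we have $-k^{-1}\log W_k\to\gamma$. So the upper limit is always at least $\gamma$.

Finally let $\beta>0$. Choose indices $n$ with $q_n^{-1}\log q_{n+1}\to\beta$, and take $k=\lfloor(\log q_{n+1})^2\rfloor$. For large $n$ we have $q_n\le2k$ and $Ck<q_{n+1}$. Thus $\log\Delta(Ck)=o(k)$, while
$$-k^{-1}\log W_k\to\max\{0,\gamma-2\beta\}.$$
By Theorem 1(c), the lower limit equals this value. ∎
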